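\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoA}{Theorem}
\newtheorem{lemA}[theoA]{Lemma}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The weak disorder phase of the VRJP]{The weak disorder phase of the Vertex Reinforced Jump Process: moments of all orders and equality of critical points}
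\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Vertex Reinforced Jump Process (VRJP) is transient exactly when a positive martingale, introduced by Sabot and Zeng, has a non-zero limit. Berger, Legrand, Poudevigne-Auboiron and Sabot proved that this martingale is bounded in some $L^{1+\delta}$ in the transient phase of the half-space, and in every $L^p$ on $\Z^d$, $d\ge4$, above the slab critical point. We prove that on any locally finite weighted graph, transience implies that the martingale and its inverse are bounded in every $L^p$. We also prove that $\Z^d$ and the half-space have the same critical point, that it equals the slab critical point when $d\geq4$, and that the VRJP is recurrent at this point. This settles both numbered conjectures of those authors, and extends the invariance principle to the whole transient phase of $\Z^d$, $d\ge3$. The proofs rest on a concentration inequality for the effective weight between two vertices.
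\end{abstract}
\maketitle

\section{Introduction}

\subsection{The VRJP and its random potential}

A \emph{network} $\cG=(V,W)$ is a connected, locally finite graph without loops whose edges carry conductances $W_{x,y}=W_{y,x}>0$. We put $W_{x,y}=0$ for non-adjacent vertices. The VRJP \cite{DV02} is the process $(Z_s)_{s\ge0}$ which jumps from $x$ to $y$ at rate
\[
W_{x,y}L_y(s),\qquad\text{where}\quad L_y(s)=1+\int_0^s\ind_{\{Z_u=y\}}\,du .
\]
It is linked to the Edge Reinforced Random Walk and to the $\HH^{2|2}$ sigma model \cite{ST15}. We study it through the random potential $\beta=(\beta_x)_{x\in V}$ of \cite{STZ17,SZ19}, whose law $\nu_V^W$ is determined by
\begin{equation}\label{laplace}
\E\big[e^{-\frac12\la\lambda,\beta\ra}\big]=\prod_{x\in V}(1+\lambda_x)^{-1/2}\prod_{\{x,y\}:\,x\sim y}e^{-W_{x,y}(\sqrt{(1+\lambda_x)(1+\lambda_y)}-1)}
\end{equation}
for finitely supported $\lambda\ge0$. Let $H=\beta-W$. For finite $U\subset V$, the block $H_{U,U}$ is a.s.\ positive definite. Its inverse $G^U$ has non-negative entries.

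\subsection{The martingale and the phase transition}

Let $\cG$ be infinite. For finite $U$, let $\psi_U$ be the function which equals $1$ outside $U$ and satisfies $H\psi_U=0$ on $U$. It is a polymer partition function:
\begin{equation}\label{polymer}
\psi_U(x)=\sum_{\sigma}\prod_{i=0}^{|\sigma|-1}\frac{W_{\sigma_i,\sigma_{i+1}}}{\beta_{\sigma_i}},
\end{equation}
the sum being over paths from $x$ stopped on leaving $U$. Fix finite connected sets $V_n\uparrow V$ and write $\psi_n=\psi_{V_n}$.

\begin{theoA}[{\cite[Theorem 1]{SZ19}}]\label{thA}
For each $x$, $(\psi_n(x))_n$ is a positive martingale of mean one, and its limit $\psi_\infty(x)$ does not depend on $(V_n)$. Almost surely, $G^{V_n}(x,y)$ increases to a finite limit $\widehat G(x,y)$, and $\psi_\infty$ is either positive everywhere or identically zero. The probability of the first case is the probability that the VRJP is transient.
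\end{theoA}

We say that \emph{weak disorder} holds if $\P(\psi_\infty>0)>0$. For a graph with constant conductances $W$, let $W_c$ be the infimum of the values of $W$ at which weak disorder holds. By Poudevigne's monotonicity theorem \cite{Pou24}, weak disorder holds for all $W>W_c$, and $W_c=\infty$ if simple random walk is recurrent. For $d\ge3$ one has $0<W_c(\Z^d)<\infty$, by \cite{DS10,DSZ10,ST15} (see also \cite{ACK14}).

\subsection{Earlier results on moments}

Sabot and Zeng \cite{SZ19} asked whether transience implies that $\psi_n$ is bounded in $L^2$. The estimates of \cite{DSZ10} bound a given moment on $\Z^d$, $d\geq 3$, once $W$ is large enough in terms of its order. Rapenne \cite{Rap} proved uniform integrability in the transient phase of $\Z^d$, and boundedness in every $L^p$ on trees.

The closest work, and to our knowledge the strongest on lattices, is that of Berger, Legrand, Poudevigne-Auboiron and Sabot \cite{BLPS}. Let $\HH_d=\Z^{d-1}\times\Z_+$ and
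\[
W_c^{\rm slab}(\Z^d)=\inf_{k\ge1}W_c\big(\Z^{d-1}\times\{-k,\dots,k\}\big).
\]
They prove that weak disorder on $\HH_d$ implies a bound in $L^{1+\delta}$ for some $\delta>0$. They also prove that all moments are bounded on $\Z^d$ when $d\ge4$ and $W>W_c^{\rm slab}$. They conjecture that all moments are bounded as soon as $W>W_c$, and that the critical points above coincide. In dimension three, they leave open whether all moments are bounded at even one value of $W$.

\section{Statement of the results}

\subsection{Main results I: moments of all orders}

\begin{theorem}\label{thmoments}
Let $\cG$ be any infinite network on which weak disorder holds. Then for every $x\in V$ and $p\ge1$,
\[
\sup_{U\ni x\ \mathrm{finite}}\E\big[\psi_U(x)^p+\psi_U(x)^{-p}+G^U(x,x)^p\big]<\infty .
\]
In particular $\psi_\infty>0$ a.s., and $\psi_n(x)\to\psi_\infty(x)$ in every $L^p$.
\end{theorem}

This answers the question of \cite{SZ19} and proves the moment conjecture of \cite{BLPS}.

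\begin{remark}\rm
On $\HH_d$, the martingale $M_n$ of \cite{BLPS} is defined on infinite slabs. It is an $L^p$ limit of variables $\psi_U(0)$ with $U$ finite \cite[Section 3.4]{BLPS}. A diagonal choice of exhaustion gives $M_\infty=\psi_\infty(0)$, and Theorem~\ref{thmoments} bounds $M_n$ in every $L^p$ under weak disorder.
\end{remark}

On $\Z^d$ we also obtain a quantitative tail bound.

\begin{proposition}\label{proptail}
Let $d\ge3$ and $W>W_c(\Z^d)$. There is $c>0$ such that, for all large $r$,
\[
\P\big(|\log\psi_\infty(0)|>r\big)\le\exp\Big(-c\,\frac{r^{d-1}}{(\log r)^{d-2}}\Big).
\]
\end{proposition}

The invariance principle \cite[Theorem 3]{SZ19} is stated for large $W$. As recorded in \cite[Section 3.2]{BLPS}, its proof applies whenever $\E[\psi_\infty(0)^2]$ and $\E[\psi_\infty(0)^{-2}]$ are finite. Theorem~\ref{thmoments} therefore gives the following.

\begin{corollary}
Let $d\ge3$ and $W>W_c(\Z^d)$, and let $(\widetilde Z_k)$ be the jump chain of the VRJP on $\Z^d$. Then $(\widetilde Z_{\lfloor nt\rfloor}/\sqrt n)_{t\geq0}$ converges in law to a Brownian motion with covariance $\sigma^2\mathrm{Id}$, where $0<\sigma^2<\infty$.
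\end{corollary}

\subsection{Main results II: the critical points}

\begin{theorem}\label{thcrit}
Let $d\ge3$.
\begin{itemize}
\item[(i)] $W_c(\Z^d)=W_c(\HH_d)=W_c(\Z_+^d)$.
\item[(ii)] If $d\ge4$, then $W_c^{\rm slab}(\Z^d)=W_c(\Z^d)$.
\item[(iii)] At $W=W_c(\Z^d)$, one has $\psi_\infty=0$ a.s.\ on $\Z^d$, $\HH_d$ and $\Z_+^d$. In particular the critical VRJP is recurrent.
\end{itemize}
\end{theorem}

For $d\le2$ the three values in (i) are infinite, so (i) and (ii) prove the other conjecture of \cite{BLPS}. Part (ii) is the analogue of the Grimmett--Marstrand theorem \cite{GM90}. Part (iii) was predicted in \cite[Section 2.4]{BLPS}.

Theorem~\ref{thcrit} comes from a finite-size criterion, whose simplest case is the following.

\begin{theorem}\label{thres}
Let $\cG$ be an infinite network in which the electrical resistance from every vertex to infinity is at most $1/42$. Then the VRJP is a.s.\ transient.
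\end{theorem}

This gives a short proof that $W_c(\Z^d)<\infty$ for $d\ge3$, a fact previously obtained from the multiscale analysis of \cite{DSZ10}. For other transience results, see \cite{ACK14} on non-amenable graphs and \cite{DMR25} on long-range conductances. Combined with \cite[Theorem 4]{Pou24}, Theorem~\ref{thres} shows that an infinite vertex-transitive graph has $W_c<\infty$ if and only if its simple random walk is transient.

We prove nothing about the rate of decay of $\psi_n$ when $W\le W_c$, and we do not claim that the exponent in Proposition~\ref{proptail} is optimal.

\subsection{Comparison with earlier methods}

The $L^{1+\delta}$ bound of \cite{BLPS} adapts an argument of Junk \cite{Junk22} for directed polymers. One stops the martingale and compares what remains, in the convex order, with a fresh copy. Revealing $\beta$ removes vertices from the graph, which is why a half-space is needed there.

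We keep the idea of stopping and comparing, but apply it to the walk itself. After a stopping time, the VRJP is a VRJP on the \emph{same} graph with larger conductances. This leads to the inequality
\begin{equation}\label{key}
\E\big[e^{-\lambda\Gamma}\big]\le(1+\lambda)^{-\E[\Gamma]},\qquad\lambda\ge0,
\end{equation}
where $\Gamma$ is the effective weight between two vertices, a variable introduced in \cite{Pou24}. A lower bound on the mean of $\Gamma$ thus controls its negative moments.

Two further ingredients are borrowed. Section~\ref{seccrit} uses a continuity argument with a forbidden interval, as in lace expansion proofs. Section~\ref{secfree} uses the entropy method for harmonic functions, for which see \cite{BDKY15}. For large $W$, the Liouville property of the VRJP environment was established by Gerard \cite{Ger20}.

\subsection{Organisation of the paper}
Section~\ref{secprel} collects known facts. Section~\ref{secconc} proves \eqref{key}. Section~\ref{secmom} proves Theorem~\ref{thmoments} and Proposition~\ref{proptail}. Section~\ref{seccrit} proves the finite-size criterion and Theorem~\ref{thres}, and Section~\ref{secfree} proves Theorem~\ref{thcrit}.

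\section{Preliminary material on the $\beta$-potential}\label{secprel}

\subsubsection*{Notation}
For a non-negative vector $\theta$, we write $|\theta|$ for the sum of its entries. We set $\Lambda_R=\{-R,\dots,R\}^d$. The inverse Gaussian law $\IG(1,a)$ has density $\sqrt{a/(2\pi y^3)}\,e^{-a(y-1)^2/(2y)}$ on $(0,\infty)$. If $Y$ has this law, then
\begin{equation}\label{IG}
\E[Y]=1,\qquad \E\big[e^{-\frac\lambda2aY}\big]=e^{-a(\sqrt{1+\lambda}-1)},\qquad a(Y+Y^{-1}-2)\sim\chi^2_1 .
\end{equation}
We use standard facts on electrical networks from \cite[Chapter 2]{LP16}.

\subsection{Restriction and conditioning}

Let $V$ be finite, let $W$ be a symmetric non-negative matrix (diagonal entries are allowed), and let $\eta\in\R_+^V$. Write $G=H^{-1}$.

\begin{lemA}[{\cite[Lemmas 4 and 5]{SZ19}, \cite{LW20}}]\label{lemB}
The measure
\[
\nu_V^{W,\eta}(d\beta)=\frac{\ind_{\{H>0\}}}{\sqrt{(2\pi)^{|V|}\det H}}\;e^{-\frac12\la1,H1\ra-\frac12\la\eta,G\eta\ra+|\eta|}\,d\beta
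\]
is a probability measure, and for a finite network $\nu_V^{W,0}=\nu_V^W$. Let $V=U\sqcup S$. Under $\nu_V^{W,\eta}$, the restriction $\beta_U$ has law $\nu_U^{W_{U,U},\,\eta_U+W_{U,S}1}$. Given $\beta_U$, the law of $\beta_S$ is $\nu_S^{\check W,\check\eta}$, where
\[
\check W=W_{S,S}+W_{S,U}G^UW_{U,S},\qquad\check\eta=\eta_S+W_{S,U}G^U\eta_U .
\]
\end{lemA}

The Schur complement formula gives $G_{S,S}=(\beta_S-\check W)^{-1}$ and $(G\eta)_S=G_{S,S}\check\eta$. The next identities are known; we recall the short proof.

\begin{lemma}\label{lemid}
Let $\beta\sim\nu_V^{W,\eta}$ and $\theta\in\R_+^V$.
\begin{itemize}
\item[(a)] If $\eta\neq0$, then $\la\eta,G\eta\ra/|\eta|\sim\IG(1,|\eta|)$.
\item[(b)] If $\eta=0$, then $\la\theta,G\theta\ra$ has the law of $|\theta|^2/\xi$, where $\xi\sim\chi_1^2$.
\item[(c)] If $\theta\le\eta$, then $\E\la\theta,G\eta\ra=|\theta|$ and $\E\la\theta,G\theta\ra=\mathrm{Var}\la\theta,G\eta\ra$.
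\end{itemize}
\end{lemma}

\begin{proof}
For $s\ge0$ the measure $\nu_V^{W,\eta+s\theta}$ has mass one, that is,
\[
\E\big[e^{-s\la\theta,G\eta\ra-\frac{s^2}2\la\theta,G\theta\ra}\big]=e^{-s|\theta|}.
\]
Taking $\theta=\eta$ gives (a), and taking $\eta=0$ gives (b). For (c), expand to second order at $s=0$. This is allowed because $0\le\la\theta,G\theta\ra\le\la\theta,G\eta\ra\le\la\eta,G\eta\ra$, and the last variable has all moments by (a).
\end{proof}

\subsection{Rooted partition functions}

On a finite network, with $\beta\sim\nu_V^W$, set
\[
X^o(x)=\frac{G(x,o)}{G(o,o)},\qquad o,x\in V.
\]
Then $X^o(o)=1$ and $HX^o=0$ off $o$. Equivalently, $X^o(x)$ is the sum \eqref{polymer} over paths from $x$ stopped on reaching $o$.

The entry $G(x,o)$ is a sum over all paths from $x$ to $o$, and those which visit $z$ contribute $X^z(x)G(z,o)$. Hence
\begin{equation}\label{super}
X^o(x)\ge X^z(x)\,X^o(z).
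\end{equation}
Keeping a single self-avoiding path $x=x_0,\dots,x_k=o$ gives
\begin{equation}\label{path}
X^o(x)^{-1}\le\prod_{i<k}\frac{\beta_{x_i}}{W_{x_i,x_{i+1}}}.
\end{equation}
On any network, the one-site case of \eqref{laplace} extends analytically to $\lambda>-1$ and yields
\begin{equation}\label{expmom}
\E\big[e^{\beta_x/4}\big]\le\sqrt2\,\exp\Big(\sum_yW_{x,y}\Big).
\end{equation}

\begin{lemma}\label{lemcont}
For a fixed finite set $V$ and $q>0$, the map $W\mapsto\E[X^o(x)^{-q}]$ is finite and continuous on the set of conductances that make $V$ connected.
\end{lemma}

\begin{proof}
The law of $\beta$ is weakly continuous in $W$ by \eqref{laplace}. The variable $X^o(x)$ is continuous in $(W,\beta)$ on the open set $\{H>0\}$. Finally, \eqref{path} and \eqref{expmom} give uniform integrability, locally in $W$.
\end{proof}

For an infinite network and a finite set $U$, the \emph{wired network} $\cG_U$ is obtained by merging $V\setminus U$ into one vertex $\star$. Whenever vertices are merged, parallel conductances are added and loops are deleted. By \eqref{laplace}, $\beta_U$ has the same law in $\cG$ and in $\cG_U$. We may therefore identify $\psi_U$ with the field $X^\star$ of $\cG_U$.

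\subsection{Convex monotonicity and the mixture representation}

\begin{theoA}[{\cite[Theorems 5 and 6]{Pou24}}]\label{thC}
Let the finite network $\cG'$ be obtained from the finite network $\cG$ by adding vertices and edges, increasing conductances, and merging vertices. Let $\pi:V\to V'$ be the natural map. Then for $o\in V$, $\theta\in\R_+^V\setminus\{0\}$ and convex $f:(0,\infty)\to\R_+$,
\[
\E_{\cG'}\Big[f\Big(\sum_{x\in V}\theta_xX^{\pi o}(\pi x)\Big)\Big]\le\E_{\cG}\Big[f\Big(\sum_{x\in V}\theta_xX^o(x)\Big)\Big].
\]
\end{theoA}

The cited theorems treat increasing conductances, possibly from zero, and merging. To add a vertex, first attach it by a single edge. By Lemma~\ref{lemB}, this does not change the law of $G$ on the old vertices.

\begin{theoA}[{\cite[Theorem 2]{ST15}, \cite[Theorem 3]{STZ17}}]\label{thD}
On a finite network, run the VRJP from $a$ with the clock $\sum_x(L_x(s)^2-1)$. The resulting process is a mixture, over $\beta\sim\nu_V^W$, of Markov jump processes with rates $\frac12W_{x,y}X^a(y)/X^a(x)$.
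\end{theoA}

\subsection{A flow in the orthant}

A \emph{unit flow} from a finite set $B$ to infinity is a flow $\vartheta$ whose divergence vanishes off $B$ and sums to $1$ on $B$. Its energy is $\sum_e\vartheta_e^2/W_e$.

\begin{lemma}\label{lemflow}
Let $k\ge3$ and $R\ge1$. In $\Z_+^k$ with unit conductances, there is a unit flow from $\{0,\dots,R\}^k$ to infinity with energy at most $a_kR^{2-k}$, where $a_k$ depends only on $k$.
\end{lemma}

\begin{proof}
Consider the oriented path from $0$ traced by a P\'olya urn with initially one ball of each of $k$ colours. At step $j$ it is uniform on $\{|x|_1=j\}$. Let $\vartheta_e$ be the probability that it crosses $e$ after step $R$. The energy of $\vartheta$ is at most $\sum_{j\ge R}\binom{j+k-1}{k-1}^{-1}$.
\end{proof}

\section{A concentration inequality for the effective weight}\label{secconc}

In this section the network is finite.

\subsection{The effective weight}

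Fix $o\in V$ and a non-empty set $B\subset V\setminus\{o\}$. Let $U=V\setminus(B\cup\{o\})$ and define
\[
\check\eta=W_{B,o}+W_{B,U}G^UW_{U,o},\qquad\Gamma(B,o)=|\check\eta|,\qquad m(B,o)=\E[\Gamma(B,o)].
\]
The \emph{effective weight} $\Gamma(B,o)$ is positive and depends only on $\beta_U$. For single vertices, $\Gamma(a,b)=\Gamma(b,a)$. We also set
\[
Y(B,o)=\frac1{|\check\eta|}\sum_{x\in B}\check\eta_xX^o(x).
\]
This is a convex combination of the values of $X^o$ on $B$. We drop $(B,o)$ from the notation when it is clear.

\begin{lemma}\label{lemY}
Given $\beta_U$, the law of $Y$ is $\IG(1,\Gamma)$. Moreover, $\Gamma Y$ is the effective conductance between $B$ and $o$ for the conductances $c_{x,y}=W_{x,y}X^o(x)X^o(y)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemB} twice, first restricting to $V\setminus\{o\}$ and then conditioning. Given $\beta_U$, the vector $\beta_B$ has law $\nu_B^{\check W,\check\eta}$, and $X^o=(\beta_B-\check W)^{-1}\check\eta$ on $B$. The first claim is then Lemma~\ref{lemid}(a).

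Let $g$ equal $0$ on $B$, $1$ at $o$, and $G^UW_{U,o}$ on $U$. Since $Hg=HX^o=0$ on $U$, the ratio $g/X^o$ is $c$-harmonic on $U$. It is thus the voltage with values $0$ on $B$ and $1$ at $o$. The current entering $x\in B$ is $X^o(x)\sum_yW_{x,y}g(y)=X^o(x)\check\eta_x$, and summing over $B$ gives $\Gamma Y$.
\end{proof}

\begin{lemma}\label{lemthomson}
Let $\vartheta$ be a unit flow from $B$ to $o$ with energy at most $1/\kappa$. Suppose that $\E[X^o(y)^{-2}]\le A$ for every endpoint $y$ of an edge used by $\vartheta$. Then $m(B,o)\ge\kappa/A$.
\end{lemma}

\begin{proof}
Thomson's principle gives $1/(\Gamma Y)\le\sum_e\vartheta_e^2/c_e$. By Cauchy--Schwarz, the right side has mean at most $A/\kappa$. Since $m=\E[\Gamma Y]$, Jensen's inequality concludes.
\end{proof}

\subsection{Step 1. The mean is monotone}

\begin{lemma}\label{lemrayleigh}
For distinct vertices $a$ and $b$, the mean $m(a,b)$ is a non-decreasing function of each conductance.
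\end{lemma}

\begin{proof}
Let $U=V\setminus\{a,b\}$, $\theta=W_{U,a}$ and $\eta=W_{U,a}+W_{U,b}$. Then $\beta_U\sim\nu_U^{W_{U,U},\eta}$ and $\Gamma=W_{a,b}+\la\theta,G^U(\eta-\theta)\ra$. By Lemma~\ref{lemid}(c),
\begin{equation}\label{varformula}
m(a,b)=W_{a,b}+|\theta|-\mathrm{Var}\la\theta,G^U\eta\ra .
\end{equation}
The vector $G^U\eta$ is the field $X^\star$ of the network in which $a$ and $b$ are merged into $\star$.

Increase the conductance of an edge that does not contain $a$. Then $W_{a,b}$ and $\theta$ are unchanged, and so is the mean $|\theta|$ of $\la\theta,G^U\eta\ra$. By Theorem~\ref{thC}, the variance in \eqref{varformula} does not increase, so $m(a,b)$ does not decrease.

Since $m(a,b)=m(b,a)$, the same holds for an edge that does not contain $b$. The only remaining edge is $\{a,b\}$, for which the claim is clear from \eqref{varformula}.
\end{proof}

\subsection{Step 2. Stopping the walk}

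\begin{proposition}\label{propkey}
For all $\lambda\ge0$, one has $\E[e^{-\lambda\Gamma(B,o)}]\le(1+\lambda)^{-m(B,o)}$.
\end{proposition}

\begin{proof}
Merging $B$ into one vertex changes neither the law of $\beta_U$ nor the expression of $\Gamma$ in terms of $\beta_U$. So it is enough to treat $\Gamma=\Gamma(b,a)$ for two vertices $a$ and $b$. Start the VRJP at $a$, let $T$ be the hitting time of $b$, and set
\[
\zeta_W(t)=P_a\big(L_a(T)>t\big),\qquad t\ge1.
\]

We first compute $\zeta_W$. In the clock of Theorem~\ref{thD}, the time spent at $a$ before hitting $b$ is $L_a(T)^2-1$. Given $\beta$, the jump rates are $c_{x,y}/(2X^a(x)^2)$, where $c_{x,y}=W_{x,y}X^a(x)X^a(y)$ and $X^a(a)=1$. This time is therefore exponential, with rate half the effective conductance between $a$ and $b$. By Lemma~\ref{lemY} and \eqref{IG},
\begin{equation}\label{zeta}
\zeta_W(t)=\E\big[e^{-\frac12(t^2-1)\Gamma Y}\big]=\E\big[e^{-(t-1)\Gamma}\big].
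\end{equation}
Thus $\zeta_W$ is continuous on $[1,\infty)$ and smooth on $(1,\infty)$, with $\zeta_W(1)=1$. Writing $m_W=\E[\Gamma]$, we also have $(1-\zeta_W(s))/(s-1)\to m_W$ as $s\downarrow1$.

Now fix $t>1$ and let $\tau=\inf\{u:L_a(u)>t\}$. Then $Z_\tau=a$, $L_a(\tau)=t$ and $\{\tau<T\}=\{L_a(T)>t\}$. Put $\ell_x=L_x(\tau)\geq 1$.

After $\tau$, change the clock so that one unit of new time at $x$ corresponds to $\ell_x$ units of old time. The variables $L'_x=L_x/\ell_x$ start from $1$ and grow at unit speed while the walk is at $x$. The jump rate from $x$ to $y$ becomes $\ell_x\ell_yW_{x,y}L'_y$. By the strong Markov property of $(Z,L)$, the new process is, given the past, a VRJP from $a$ with conductances
\[
W'_{x,y}=\ell_x\ell_yW_{x,y}\ge W_{x,y}.
\]
Consequently, for $s>1$,
\[
\zeta_W(t)-\zeta_W(ts)=E_a\big[\ind_{\{\tau<T\}}\big(1-\zeta_{W'}(s)\big)\big].
\]
Divide by $s-1$ and let $s\downarrow1$. Fatou's lemma and Lemma~\ref{lemrayleigh} give
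\[
-t\,\zeta_W'(t)\ge E_a\big[\ind_{\{\tau<T\}}\,m_{W'}\big]\ge m_W\,\zeta_W(t).
\]
Integrating, $\zeta_W(t)\le t^{-m_W}$. By \eqref{zeta}, this is the claim.
\end{proof}

\begin{corollary}\label{corY}
Let $Y=Y(B,o)$ and $m=m(B,o)$. For $r\ge0$ and $1\le q<m$,
\[
\P(|\log Y|\ge r)\le(\cosh r)^{-m},\qquad\E\big[Y^q+Y^{-q}\big]\le\frac{2^q\,m}{m-q}.
\]
\end{corollary}

\begin{proof}
Let $J=(Y+Y^{-1})/2$. By Lemma~\ref{lemY} and \eqref{IG}, the variable $\xi=2\Gamma(J-1)$ has law $\chi_1^2$ and is independent of $\Gamma$. Since $\P(\xi\ge2v)\le e^{-v}$ for $v\geq 0$, we get for $u\ge1$
\[
\P(J\ge u)\le\E\big[e^{-(u-1)\Gamma}\big]\le u^{-m}.
\]
Take $u=\cosh r$ for the first bound. For the second, use $Y^q+Y^{-q}\le(2J)^q$.
\end{proof}

\section{Proof of Theorem~\ref{thmoments}}\label{secmom}

For a finite set $B\subset V_n$, let $\Gamma_n(B)$, $m_n(B)$ and $Y_n(B)$ be the quantities of Section~\ref{secconc} for the wired network $\cG_{V_n}$ with root $\star$. The variables $\Gamma_n(B)$ and $Y_n(B)$ are functions of $\beta_{V_n}$.

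\subsection{Step 1. Large sets have large mean effective weight}

\begin{lemma}\label{lemlarge}
Under weak disorder, $\liminf_{n\to\infty}m_n(V_k)$ tends to infinity as $k\to\infty$.
\end{lemma}

\begin{proof}
The Laplacian of the conductances $W_{x,y}\psi_n(x)\psi_n(y)$, killed outside $V_n$, is the matrix $\psi_nH_{V_n,V_n}\psi_n$. Its inverse is
\[
g_n(x,y)=\frac{G^{V_n}(x,y)}{\psi_n(x)\psi_n(y)}.
\]
By Lemma~\ref{lemY} and the variational formula for effective resistance,
\[
\frac1{\Gamma_n(B)Y_n(B)}=\min_\mu\la\mu,g_n\mu\ra,
\]
where $\mu$ runs over the probability measures on $B$.

Work on the event $E=\{\psi_\infty>0\}$. There $g_n$ converges pointwise to
\[
g(x,y)=\frac{\widehat G(x,y)}{\psi_\infty(x)\psi_\infty(y)}<\infty.
\]
Since $H\psi_\infty=0$, the same conjugation shows that $g$ is the Green kernel of the conductances $W_{x,y}\psi_\infty(x)\psi_\infty(y)$. This electrical network is thus transient. Moreover $1/(\Gamma_n(B)Y_n(B))$ converges to its resistance $\cR(B)$ from $B$ to infinity.

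A transient network carries a unit flow of finite energy from a vertex to infinity. Discarding the edges with both ends in $V_k$ leaves, for large $k$, a unit flow from $V_k$ to infinity, whose energy tends to zero. Hence $\cR(V_k)\downarrow0$ on $E$. Since $m_n=\E[\Gamma_nY_n]$, Fatou's lemma gives
\[
\liminf_{n\to\infty}m_n(V_k)\ge\E\big[\ind_E/\cR(V_k)\big].
\]
The right side tends to infinity because $\P(E)>0$.
\end{proof}

\subsection{Step 2. From an average to a single vertex}

Fix $x$ and $p\ge1$. By Lemma~\ref{lemlarge}, there is a finite connected set $B\ni x$ such that $m_n(B)\ge4p$ for all large $n$. For such $n$, Corollary~\ref{corY} gives $\E[Y_n(B)^{\pm2p}]\le2^{2p+1}$.

For $y\in V_n$ and $z\sim y$, the equation $H\psi_n(y)=0$ implies
\begin{equation}\label{harnack}
W_{y,z}\,\psi_n(z)\le\beta_y\,\psi_n(y).
\end{equation}
Let $w$ be the smallest conductance of an edge meeting $B$. Applying \eqref{harnack} along self-avoiding paths in $B$ gives
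\[
\frac{\max_B\psi_n}{\min_B\psi_n}\le D:=\prod_{y\in B}\max(1,\beta_y/w).
\]
The variable $D$ does not depend on $n$, and it has all moments by \eqref{expmom}. Since $Y_n(B)$ lies between $\min_B\psi_n$ and $\max_B\psi_n$, we have $\psi_n(x)^{\pm1}\le D\,Y_n(B)^{\pm1}$. By Cauchy--Schwarz, for all large $n$,
\[
\E\big[\psi_n(x)^{\pm p}\big]\le\big(2^{2p+1}\,\E[D^{2p}]\big)^{1/2}.
\]
Any finite $U\ni x$ lies in $V_n$ for large $n$, and $\cG_U$ is then obtained from $\cG_{V_n}$ by merging vertices. By Theorem~\ref{thC}, the same bound holds for $\psi_U(x)$.

It remains to bound $G^U(x,x)$. Let $\Gamma=\Gamma(x,\star)$ in $\cG_U$. The Schur complement formula gives $G^U(x,x)=\psi_U(x)/\Gamma$. By Lemma~\ref{lemY} and \eqref{IG}, the variable $\xi=\Gamma(\psi_U(x)+\psi_U(x)^{-1}-2)$ has law $\chi_1^2$ and is independent of $\Gamma$. Hence
\[
\E[\xi^{2p}]\;\E[\Gamma^{-2p}]=\E\big[(\psi_U(x)+\psi_U(x)^{-1}-2)^{2p}\big],
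\]
which is bounded uniformly in $U$. Cauchy--Schwarz now bounds $\E[G^U(x,x)^p]$.

Finally, Fatou's lemma gives $\E[\psi_\infty(x)^{-1}]<\infty$, so $\psi_\infty>0$ a.s. \qed

\begin{remark}\label{remmono}\rm
Weak disorder is thus equivalent to $\sup_n\E[\psi_n(x)^2]<\infty$. By Theorem~\ref{thC}, it is preserved when vertices and edges are added or conductances are increased. On $\Z^d$ with constant conductances, the bounds of Theorem~\ref{thmoments} are uniform in $x$, by translation invariance.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{proptail}]
Remark~\ref{remmono} and Lemmas~\ref{lemflow} and~\ref{lemthomson} give $c_1>0$ such that $m_n(\Lambda_R)\ge c_1R^{d-2}$ whenever $\Lambda_R\subset V_n$. Take $R=\lfloor r/(2d^2\log r)\rfloor$.

Suppose that $\beta_y\le Wr^d$ for all $y\in\Lambda_R$. Then \eqref{harnack}, used along paths of length at most $dR$, gives $|\log\psi_n(0)-\log Y_n(\Lambda_R)|\le r/2$. By \eqref{expmom} and Corollary~\ref{corY},
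\[
\P\big(|\log\psi_n(0)|>r\big)\le\sqrt2\,e^{2dW}|\Lambda_R|\,e^{-Wr^d/4}+\big(\cosh(r/2)\big)^{-c_1R^{d-2}}.
\]
Letting $n\to\infty$ gives the result.
\end{proof}

\section{A finite-size criterion for transience}\label{seccrit}

If $Q$ is a finite connected subnetwork of $\cG$, we write $\E_Q$ for the expectation in the network $Q$ alone, that is, with free boundary conditions.

\begin{proposition}\label{propcrit}
Let $\cG$ be an infinite network, $F\subset V$ a non-empty set, $q\ge4$ and $K\ge1$. Suppose that for each $x\in F$ there are a finite set $B_x\subset F$ and a finite connected subnetwork $Q_x\supset B_x\cup\{x\}$ such that:
\begin{itemize}
\item[(a)] $\sum_{z\in B_x}\E_{Q_x}[X^z(x)^{-q}]\le K^q$;
\item[(b)] some unit flow from $B_x$ to infinity uses only edges with both ends in $F$ and has energy at most $1/(42K^2)$.
\end{itemize}
Then $\psi_\infty>0$ a.s.
\end{proposition}

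\begin{proof}
Fix $n$. For $h\ge0$, let $\cG^h$ be the wired network $\cG_{V_n}$ with an extra conductance $h$ between $\star$ and each vertex of $V_n$. Let $\pi$ send $V\setminus V_n$ to $\star$ and fix $V_n$. Define
\[
A(h)=\max_{x\in F}\E_{\cG^h}\big[X^\star(\pi x)^{-2}\big].
\]
This is a maximum of finitely many functions, so it is continuous on $[0,\infty)$ by Lemma~\ref{lemcont}. For $x\in V_n$ we have $\Gamma(x,\star)\ge h$. Corollary~\ref{corY} with $B=\{x\}$ therefore gives $A(6)\le6$.

We claim that, for every $h\geq0$,
\begin{equation}\label{forbidden}
A(h)\le7K^2\quad\Longrightarrow\quad A(h)\le\sqrt{48}\,K^2 .
\end{equation}
Assume the left side. Fix $x\in F\cap V_n$, since the other vertices contribute the value $1$ to the maximum. In $\cG^h$, set
\[
D=\max_{z\in B_x}X^{\pi z}(x)^{-1}.
\]
The network $\cG^h$ is obtained from $Q_x$ by the operations of Theorem~\ref{thC}. Hence (a) gives $\E[D^q]\le K^q$, and so $\E[D^4]\le K^4$.

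If $B_x\not\subset V_n$, then $\pi z=\star$ for some $z\in B_x$. In that case $X^\star(x)^{-1}\le D$ and $\E[X^\star(x)^{-2}]\le K^2$.

Suppose now that $B_x\subset V_n$. The flow in (b) induces a unit flow from $B_x$ to $\star$ in $\cG^h$, with no larger energy, whose edges have their ends in $\pi(F)$. Lemma~\ref{lemthomson} gives
\[
m(B_x,\star)\ge\frac{42K^2}{A(h)}\ge6.
\]
By Corollary~\ref{corY}, the variable $Y=Y(B_x,\star)$ satisfies $\E[Y^{-4}]\le48$. By \eqref{super}, $X^\star(x)\ge X^\star(z)/D$ for every $z\in B_x$, and hence $X^\star(x)\ge Y/D$. Cauchy--Schwarz gives $\E[X^\star(x)^{-2}]\le\sqrt{48}\,K^2$. This proves \eqref{forbidden}.

The continuous function $A$ thus avoids the interval $(\sqrt{48}K^2,7K^2]$, and it lies below this interval at $h=6$. Therefore $A(0)\le7K^2$. In other words, $\E[\psi_n(x)^{-2}]\le7K^2$ for all $x\in F$ and all $n$. Fatou's lemma concludes.
\end{proof}

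\begin{proof}[Proof of Theorem~\ref{thres}]
Apply Proposition~\ref{propcrit} with $F=V$, $B_x=Q_x=\{x\}$ and $K=1$. The unit current flow from $x$ to infinity satisfies (b).
\end{proof}

\section{Proof of Theorem~\ref{thcrit}}\label{secfree}

Throughout this section $d\ge3$, and $W$ is a constant conductance at which weak disorder holds on $\Z^d$. We show that the criterion is satisfied at some $W'<W$.

\subsection{From wired to free boundary conditions}

Theorem~\ref{thmoments} concerns wired networks, whereas condition (a) concerns free ones. The next lemma links the two. Its constant does not depend on $R$.

\begin{lemma}\label{lemfree}
For every $q\ge1$ there is $K_q=K_q(d,W)\in[1,\infty)$ with the following property. For every $R\ge1$ there is a finite box $Q\supset\Lambda_R$ such that
\[
\E_Q\big[X^z(0)^{-q}\big]\le K_q\qquad\text{for all }z\in\Lambda_R .
\]
\end{lemma}

\begin{proof}
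Fix $R$ and let $N\geq 2R$. We work in the free box $\Lambda_{N+1}$, with $U=\Lambda_N$ and $S=\Lambda_{N+1}\setminus U$. Define vectors $P_x\in\R_+^S$ by
\[
P_x=(G^UW_{U,S})(x,\cdot)\quad\text{for }x\in U,\qquad P_x=\delta_x\quad\text{for }x\in S.
\]
Set $\psi(x)=|P_x|$ and $\omega_x=P_x/\psi(x)$, so that $\omega_x$ is a probability measure on $S$.

All $\Z^d$-neighbours of $U$ lie in $\Lambda_{N+1}$, so $\beta_U$ has the same law as on $\Z^d$. Hence $(\psi,G^U)$ has the law of $(\psi_U,G^U)$ on $\Z^d$. By Theorem~\ref{thmoments} and Remark~\ref{remmono}, each moment of $\psi(x)^{\pm1}$ and of $G^U(x,x)$ is bounded uniformly in $N$ and $x$.

\medskip\noindent\emph{Step 1: somewhere, nearby exit measures are close.}
Let $c_{x,y}=W\psi(x)\psi(y)$ for $x\sim y$. For $x\in U$ we have $\beta_xP_x=W\sum_{y\sim x}P_y$, and therefore
\[
\sum_{y\sim x}c_{x,y}(\omega_y-\omega_x)=0.
\]
Let $\mathcal H(x)\in[0,\log|S|]$ be the entropy of $\omega_x$; it vanishes for $x\in S$. Write $\mathrm{KL}$ for relative entropy. The last identity and Pinsker's inequality give, for $x\in U$,
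\[
\sum_{y\sim x}c_{x,y}\big(\mathcal H(x)-\mathcal H(y)\big)=\sum_{y\sim x}c_{x,y}\,\mathrm{KL}(\omega_y\,|\,\omega_x)\ge\frac12\sum_{y\sim x}c_{x,y}\|\omega_y-\omega_x\|_1^2 .
\]
Sum this over $x\in U$. On the left, the edges inside $U$ cancel. Each of the $2d(2N+1)^{d-1}$ edges from some $x\in U$ to $S$ contributes at most $W\psi(x)\log|S|$, and $\E[\psi(x)]=1$. Setting
\[
\delta_N(x)=\E\Big[\sum_{y\sim x}\psi(x)\psi(y)\|\omega_y-\omega_x\|_1^2\Big],
\]
we obtain $\sum_{x\in U}\delta_N(x)=O(N^{d-1}\log N)$.

Averaging over the translates of $\Lambda_R$ contained in $U$, we find a deterministic $v=v_N\in\Lambda_{N-R}$ such that $\sum_{x\in v+\Lambda_R}\delta_N(x)\to0$ as $N\to\infty$. For neighbours $x,y\in v+\Lambda_R$, Cauchy--Schwarz gives
\[
\E\|\omega_x-\omega_y\|_1\le\delta_N(x)^{1/2}\;\E\big[(\psi(x)\psi(y))^{-1}\big]^{1/2}\longrightarrow0 .
\]
By the triangle inequality,
\begin{equation}\label{tv}
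\max_{z\in v+\Lambda_R}\E\|\omega_v-\omega_z\|_1\longrightarrow0\qquad\text{as }N\to\infty .
\end{equation}

\medskip\noindent\emph{Step 2: the Green function of the free box.}
Write $(f,g)_S=\la f,G_{S,S}\,g\ra$. This is a scalar product on $\R^S$, and we denote its norm by $\|\cdot\|_S$. Block inversion gives, for $x,y\in U$,
\begin{equation}\label{block}
G(x,y)=G^U(x,y)+\psi(x)\psi(y)\,(\omega_x,\omega_y)_S .
\end{equation}
Given $\beta_U$, the vector $\beta_S$ has law $\nu_S^{\check W,0}$ and $G_{S,S}=(\beta_S-\check W)^{-1}$. Lemma~\ref{lemid}(b) therefore applies, conditionally on $\beta_U$, to any non-negative vector that is a function of $\beta_U$.

Fix $z\in v+\Lambda_R$. First, $\xi:=\|\omega_z\|_S^{-2}$ has law $\chi_1^2$. Next, the positive and negative parts $\rho^\pm$ of $\omega_v-\omega_z$ both have mass $\varepsilon=\frac12\|\omega_v-\omega_z\|_1$. So $\|\rho^\pm\|_S=\varepsilon/\sqrt{\xi^\pm}$, where $\xi^+$ and $\xi^-$ each have law $\chi_1^2$. Thus
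\[
\frac{\|\omega_v-\omega_z\|_S}{\|\omega_z\|_S}\le\varepsilon\sqrt\xi\,\Big(\frac1{\sqrt{\xi^+}}+\frac1{\sqrt{\xi^-}}\Big).
\]
Let $E_z$ be the event that the left side is at most $1/2$. By \eqref{tv} and tightness of the other factors, $\max_z\P(E_z^c)\to0$ as $N\to\infty$.

On $E_z$ we have $(\omega_v,\omega_z)_S\ge\frac12\|\omega_z\|_S^2=1/(2\xi)$. Hence \eqref{block} gives
\[
X^z(v)^{-1}=\frac{G(z,z)}{G(v,z)}\le\frac{2\big(\xi\,G^U(z,z)+\psi(z)^2\big)}{\psi(v)\psi(z)}\qquad\text{on }E_z.
\]
By H\"older's inequality, the $q$-th moment of the right side is at most a constant $K'_q$ that depends only on $(q,d,W)$.

On the complementary event,
\[
\E\big[X^z(v)^{-q}\ind_{E_z^c}\big]\le\P(E_z^c)^{1/2}\;\E\big[X^z(v)^{-2q}\big]^{1/2}.
\]
By \eqref{path} and \eqref{expmom}, the last factor has a bound that depends on $R$ but not on $N$. For large $N$ this term is therefore at most $1$, for every $z\in v+\Lambda_R$. The lemma follows with $K_q=K_q'+1$ and $Q=\Lambda_{N+1}-v_N$.
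\end{proof}

\subsection{Conclusion of the proof}

Take $q=4d$. For $R\ge1$, define $K=K(R)$ by $K^q=2K_q|\Lambda_R|$, so that $K^2=O(R^{1/2})$. With the constants of Lemma~\ref{lemflow}, let $a=\max_{3\le k\le d}a_k$. Since $d-2>1/2$, we can fix $R$ so large that
\begin{equation}\label{choiceR}
\frac{2a}{W}\,R^{2-d}\le\frac1{42K^2}.
\end{equation}
Let $Q$ be the box given by Lemma~\ref{lemfree}, and choose $M$ with $Q\subset\Lambda_M$. At conductance $W$ we have $\sum_{z\in\Lambda_R}\E_Q[X^z(0)^{-q}]\le K^q/2$. As $Q$ is finite, Lemma~\ref{lemcont} provides $W'\in[W/2,W)$ such that, at conductance $W'$,
\begin{equation}\label{local}
\sum_{z\in\Lambda_R}\E_Q\big[X^z(0)^{-q}\big]\le K^q .
\end{equation}
We apply Proposition~\ref{propcrit} to two graphs, both with conductances $W'$ and with $Q_x=x+Q$. In both cases we will have $B_x\subset x+\Lambda_R$, so condition (a) follows from \eqref{local}.

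\medskip\noindent\emph{The orthant.}
Take the graph $\Z_+^d$, with
\[
F=\{M,M+1,\dots\}^d,\qquad B_x=x+\{0,\dots,R\}^d.
\]
Then $Q_x\subset\Z_+^d$ for $x\in F$. Lemma~\ref{lemflow} gives a unit flow from $B_x$ to infinity inside $x+\Z_+^d\subset F$, with energy at most $aR^{2-d}/W'$. By \eqref{choiceR}, condition (b) holds. So weak disorder holds on $\Z_+^d$ at $W'$.

\medskip\noindent\emph{The slab, for $d\ge4$.}
Take the graph $\Z^{d-1}\times\{-M-R,\dots,M+R\}$, with $F=\Z^{d-1}\times\{0,\dots,R\}$. For $x=(x',x_d)\in F$, let
\[
B_x=\big(x'+\{0,\dots,R\}^{d-1}\big)\times\{0,\dots,R\}.
\]
Again $Q_x$ lies in the graph. In each of the $R+1$ layers of $F$, send mass $1/(R+1)$ along a translate of the flow of Lemma~\ref{lemflow} with $k=d-1\ge3$. The total energy is at most
\[
\frac{aR^{3-d}}{(R+1)W'}\le\frac{aR^{2-d}}{W'},
\]
so condition (b) holds. Hence weak disorder holds on this slab at $W'$.

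\medskip
Together with Remark~\ref{remmono}, this shows that every $W$ at which weak disorder holds on $\Z^d$ satisfies
\[
W>W_c(\Z_+^d)\ge W_c(\HH_d)\ge W_c(\Z^d),
\]
and also, if $d\ge4$,
\[
W>W_c^{\rm slab}(\Z^d)\ge W_c(\Z^d).
\]
Letting $W\downarrow W_c(\Z^d)$ proves (i) and (ii). Since the first inequality is strict, weak disorder cannot hold on $\Z^d$ at $W=W_c(\Z^d)$. By Remark~\ref{remmono}, it then also fails on $\HH_d$ and $\Z_+^d$ at that value. This proves (iii). \qed

\end{document}
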